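\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}

\title{\sc Large and extreme internal water waves with a critical layer bounded by the wave surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study periodic gravity waves on the interface between two fluids with different densities and constant vorticities. A.-V.~Matioc found small waves having, in each period, two stagnation points on the profile and a critical layer attached to it. We prove that these waves lie in a connected set of solutions, all with exactly the same streamline pattern, which extends to a limiting wave. The limiting profile is a graph. At its troughs it either has a corner of $120^\circ$, where both fluids stagnate, or touches the bed. The corner occurs whenever the wave number times the depth of the lower layer is at least $6$, regardless of the densities and of the size of the vorticities. Contact occurs when the lower layer is thin.
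\end{abstract}

\noindent{\small 2020 Mathematics Subject Classification: 35Q35; 76B55; 35R35; 35B32.}

\section{Introduction}

This paper is about steady periodic waves between two immiscible fluids of constant vorticity, confined by a flat bed and a rigid lid. We construct waves of large amplitude for which a critical layer, that is, a region of closed streamlines in the moving frame, hangs from the interface.

For a single fluid, small waves with an interior critical layer were obtained by Wahl\'en \cite{W}, and global branches allowing critical layers in \cite{CSV,WW}. The irrotational wave of greatest height has a stagnation point and a corner of $120^\circ$ at its crest \cite{AFT,P}. V\u arv\u aruc\u a and Weiss \cite{VW,VW2} analysed such corners by means of a monotonicity formula.

For two fluids, Matioc \cite[Theorems 3.4 and 4.1]{M} constructed small waves whose critical layer is bounded above by the profile and below by a separatrix joining two stagnation points on the profile. Other small internal waves with critical layers appear in \cite{WBS,Wh,CWW1}. At large amplitude there are global results for irrotational layers \cite{AT,ASW,CWW2} and for rotational layers without stagnation \cite{FMW}. The closest rotational result is that of Doak, Matthies, Sewell and Wheeler \cite{DMSW}. They treat equal densities and a continuous velocity field, and their branches end with stagnation on the interface or with the degeneration of a conformal map. Corners and wall contact are observed there numerically. For irrotational bores, Chen, Walsh and Wheeler \cite{CWW3} showed that the branches lead to overturning or to a gravity current.

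We show that, for pure gravity waves, the streamline pattern of \cite{M} persists all the way to a limiting wave, and we identify that wave (Theorem \ref{main}). The depths, the wavelength, the stable pair of densities, the upper vorticity and the nonzero lower vorticity are arbitrary. The limiting wave has a Stokes corner at each trough or touches the bed there, and both cases occur. We are not aware of an earlier construction of large waves with this pattern, or of a periodic wave with a Stokes corner between two moving fluids. A stream function of one sign cannot have bounded gradient in a corner of $240^\circ$; see \cite{DJ} for a nonexistence theorem in a related model. Here the critical layer makes the lower stream function change sign at the corner.

The main obstacle is that the vertical velocity of the waves in \cite{M} changes sign within a half period, so the nodal arguments of \cite{CS} do not apply. We therefore let the flux in the lower layer vary, which in \cite{M} is fixed. The stagnation points can then be moved into the troughs, and in that position the vertical velocity has one sign in both fluids. We estimate this borderline family globally and follow it by waves having the original pattern. The corner is analysed with the formula of \cite{VW} and an inequality of Sternberg--Zumbrun type \cite{SZ}. Overturning is excluded by the monotonicity of the stream function divided by the height, a quotient also used for vortex patches in \cite{HT}.

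We do not treat surface tension. As in \cite[Theorem 4.1]{M}, we consider the bifurcation point whose laminar flow has no stagnation in the upper fluid because its speed does not decrease with height there.

Section \ref{S2} contains the equations and the a priori estimates. In Section \ref{S3} we state the main result and carry out the continuation. Section \ref{S4} describes the limiting wave.

\section{The governing equations and a regularity result}\label{S2}

Let $\rho>\ov\rho>0$ be the densities and $d,\ov d>0$ the mean depths of the lower and upper fluid. Fix a wave number $k>0$ and put $L:=\pi/k$. The interface $\Gamma=\{y=\eta(x)\}$ separates
\[
\Omega^b=\{-d<y<\eta(x)\}\qquad\text{from}\qquad\Omega^t=\{\eta(x)<y<\ov d\}.
\]
After the stream functions in the moving frame are multiplied by $\sqrt\rho$ and $\sqrt{\ov\rho}$, the Euler equations become (see \cite[Section 2]{M})
\begin{equation}\label{P}
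\begin{gathered}
\left\{\begin{aligned}\Delta\psi&=\omega&&\text{in }\Omega^b,\\ \psi&=0&&\text{on }\Gamma,\\ \psi&=m&&\text{on }y=-d,\end{aligned}\right.
\qquad
\left\{\begin{aligned}\Delta\ov\psi&=\ov\omega&&\text{in }\Omega^t,\\ \ov\psi&=0&&\text{on }\Gamma,\\ \ov\psi&=\ov m&&\text{on }y=\ov d,\end{aligned}\right.\\[1ex]
|\nabla\ov\psi|^2-|\nabla\psi|^2=R(y):=Q+Gy\quad\text{on }\Gamma,
\end{gathered}
\end{equation}
where $G:=2g(\rho-\ov\rho)>0$ and $Q$ is a constant. We assume $\omega\ne0$. The sign of each stream function can be reversed separately, so we normalise
\[
\omega>0,\qquad\ov\omega\ge0 .
\]

Let $\chi$ be the indicator function of $\Omega^t$. We write $(\Psi,\gamma)$ for $(\psi,\omega)$ in $\Omega^b$ and $(\ov\psi,\ov\omega)$ in $\Omega^t$. The velocities $(u,v):=(\psi_y,-\psi_x)$ and $(\ov u,\ov v):=(\ov\psi_y,-\ov\psi_x)$ are harmonic. On $\Gamma$ we use the inclination $\theta$, the frame $\tau=(\cos\theta,\sin\theta)$, $\nu=(-\sin\theta,\cos\theta)$, the arclength measure $dS$, the curvature $\kappa=\p_\tau\theta$, and the signed speeds $q:=\psi_\nu$, $\ov q:=\ov\psi_\nu$, which we also regard as functions of $x$.

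Fix $\alpha\in(0,1)$, and let $X^j$ be the space of even, $2L$-periodic functions of class $C^{j+\alpha}$ with mean zero. A \emph{wave} is a triple $(m,\ov m,\eta)\in\R^2\times X^3$ with $-d<\eta<\ov d$ such that \eqref{P} holds for some $Q$ and $\ov q>0$ on $\Gamma$.

Differentiation along $\Gamma$ gives
\begin{equation}\label{hess}
\psi_{\tau\tau}=-\kappa q,\qquad\psi_{\tau\nu}=\p_\tau q,\qquad\psi_{\nu\nu}=\omega+\kappa q,
\end{equation}
and likewise for $\ov\psi$. Hence
\begin{equation}\label{bc}
\ov q\,\psi_{\tau\tau}-q\,\ov\psi_{\tau\tau}=0,\qquad \ov q\,\ov\psi_{\tau\nu}-q\,\psi_{\tau\nu}=\tfrac G2\sin\theta .
\end{equation}

\begin{lemma}\label{schauder}
Waves are smooth. Suppose that in some disc $\Gamma$ is a single graph over a line, $\ov q$ is bounded below by a positive constant, and $G$ and the $C^3$ norms of the graph, of $\psi$ and of $\ov\psi$ are bounded. Then all higher norms are bounded in a smaller disc.
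\end{lemma}
\begin{proof}
Since $\psi_{xx}=-v_x$, $\psi_{xy}=-v_y$ and $\psi_{yy}=\omega+v_x$, the relations \eqref{bc} are linear first order boundary conditions for the harmonic pair $(v,\ov v)$. Freeze the coefficients and insert decaying exponentials with amplitudes $A,\ov A$ for $\psi,\ov\psi$. This gives $\ov qA-q\ov A=0$ and $qA+\ov q\ov A=0$, a system with determinant $q^2+\ov q^2>0$. So the complementing condition holds. If $\Gamma,\psi,\ov\psi$ are bounded in $C^{j+\alpha}$, $j\ge2$, the Schauder theory of \cite{ADN} bounds $v,\ov v$ locally in $C^{j+\alpha}$. This bounds $\psi,\ov\psi$ in $C^{j+1+\alpha}$, and also $\Gamma$, because $\kappa=-\ov\psi_{\tau\tau}/\ov q$.
\end{proof}

Let $\W$ be the set of waves with the following properties:
\begin{itemize}
\item[(W1)] $\eta'>0$ on $(0,L)$, and $\ov u>0$ in the closure of $\Omega^t$;
\item[(W2)] $q$ has exactly one zero $x_*$ in $[0,L]$, and $0<x_*<L$, $q'(x_*)>0$;
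\item[(W3)] off $\Gamma$, the gradient $\nabla\psi$ vanishes at exactly one point per period, which is a nondegenerate interior minimum of $\psi$ on the line $x=L$.
\end{itemize}
These properties give the pattern of \cite[Theorem 4.1]{M}. Indeed, $\psi_y<0$ on $x=0$, so $\psi>0$ below the troughs and on the bed. By \eqref{hess}, the points of $\Gamma$ over $x_*$ and $2L-x_*$ are nondegenerate saddles, and one arc of $\{\psi=0\}$ enters $\Omega^b$ from each. The only interior critical value is $\min\psi<0$, so these arcs join into a separatrix. Between the separatrix and $\Gamma$ we have $\psi<0$, and this region consists of the centre and closed streamlines around it.

The borderline family is
\[
\K:=\{\text{waves with }\eta\not\equiv0,\ \ \eta'\ge0\text{ on }[0,L],\ \ q\ge0,\ \ q(0)=0\}.
\]
For a wave in $\K$ we put $b:=\eta(0)<0$ and $Y:=y-b$, and we denote by $D^b,D^t$ the parts of $\Omega^b,\Omega^t$ in $0<x<L$. Note that
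\begin{equation}\label{R}
R=\ov q(0)^2+GY,\qquad\text{and}\qquad \sqrt{GY}\le\sqrt R\le\ov q\le q+\sqrt R,\quad q<\ov q\quad\text{on }\Gamma .
\end{equation}

\begin{lemma}\label{nodal}
Every wave in $\K$ satisfies {\rm(W1)} and {\rm(W3)}. Moreover:
\begin{itemize}
\item[(a)] $v>0$ in $D^b$, $\ov v>0$ in $D^t$, $\psi<0$ in $\Omega^b\cap\{Y\ge0\}$, and $q>0$ on $(0,L]$;
\item[(b)] $\eta''(0)>0>\eta''(L)$ and $\psi_{xxy}(0,b)>0$;
\item[(c)] $\Psi_{yy}\ge\gamma$ and $\Psi\ge\gamma Y^2/2$ on $x=0$, and $u<0$ on the bed;
\item[(d)] $w:=Y\Psi_y-\Psi\ge0$ in both fluids for $Y\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
On $\Gamma\cap\{0\le x\le L\}$ we have $v=q\sin\theta\ge0$ and $\ov v=\ov q\sin\theta\ge0$. Both functions vanish on the other sides of $D^b$ and $D^t$. Clearly $\ov v\not\equiv0$. If $v\equiv0$, then $\psi$ would be a quadratic polynomial in $y$ vanishing on an interval. So $v,\ov v>0$.

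Suppose that $\eta'=0$ at a point of $(0,L)$. There $v=\ov v=0$, and Hopf's lemma gives $\ov v_y>0>v_y$. But \eqref{bc} reads $\ov q\,\ov v_y=qv_y$, a contradiction. Integrating $\psi_x<0$ horizontally from $\Gamma$ now shows that $\psi<0$ for $Y\ge0$. Hopf's lemma for the subharmonic function $\psi$ completes (a).

Suppose that $\eta''=0$ at $0$ or at $L$. At that corner of $D^b$, the functions $v,v_x,v_y,v_{xx},v_{yy}$ vanish by oddness and \eqref{hess}, and the same is true for $\ov v$. By Serrin's corner lemma \cite{Se}, $v_{xy}$ and $\ov v_{xy}$ are nonzero and have opposite signs. Differentiating the last equation of \eqref{P} twice gives $\ov q\,\ov v_{xy}=qv_{xy}$, a contradiction. At the trough $v_x=\kappa q=0$ in any case, so Serrin's lemma gives $v_{xy}<0$ there. This proves (b).

Hopf's lemma gives $\Psi_{xx}<0$ on $x=0$, away from the trough and the walls. Thus $\Psi_{yy}>\gamma$ there, so that $u<0$ below the trough and $\ov u>0$ above it. For $0<x<L$ we also have $u_x=-v_y<0$ on the bed and $\ov u_x>0$ on the lid. This proves (c), and (W1) follows from the maximum principle.

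By (a) and (c), stagnation points off $\Gamma$ lie on the crest line. In the cell $\Omega^b\cap\{0<x<2L\}$, the boundary values of $u$ are positive on one open arc and negative on the complementary open arc. By the maximum principle, $\{u>0\}$ and $\{u<0\}$ are connected. Hence $\nabla u\ne0$ on $\{u=0\}$, since otherwise at least four sectors of alternating sign would meet. In particular the zeros of $u(L,\cdot)$ are simple. If there were more than one, then $u(L,y_1)>0>u(L,y_2)$ for some $y_1<y_2$. A path in $\{u>0\}$ from $(L,y_1)$ to $\Gamma$ and its mirror image would separate $(L,y_2)$ from the bed, which is impossible. At the unique zero, $\psi_{yy}>0$, $\psi_{xy}=0$, and $\psi_{xx}>0$ by Hopf's lemma. This is (W3).

Finally, $\Delta w-2w_y/Y=-\gamma\le0$ for $Y>0$. We have $w\ge0$ on both sides of $\Gamma$, and on $Y=0$ by (a). The subharmonic function $\ov\psi$ lies below $\ov mY/(\ov d-b)$, with equality on the lid, so $w\ge0$ on the lid too. The minimum principle gives (d).
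\end{proof}

For a wave in $\K$, let $\varphi(y)$ be the horizontal mean of $\psi$, extended by zero above $\Gamma$, and let $J:=\int q\,dS$ over the half period $0<x<L$. Then $\varphi''=\omega$ on $(-d,b)$ and $\varphi(b)\le0$. With $\varphi'(b)$ denoting the derivative from below, the divergence theorem and Taylor's formula give
\begin{equation}\label{Jm}
J=\omega L|b|+L\varphi'(b),\qquad m\le-(d+b)\varphi'(b)+\tfrac\omega2(d+b)^2 .
\end{equation}

\begin{lemma}\label{bounds}
On $\K$ we have $0<m<\omega d^2/2$. The quantities $\ov m$, $Q$, $\sup|\Psi|$ and $(\ov d-\eta(L))^{-1}$ are bounded on $\K$.
\end{lemma}
\begin{proof}
Since $J\ge0$, \eqref{Jm} gives $m\le\omega(d^2-b^2)/2$. Also $m>0$ by Lemma \ref{nodal}(c).

Put $a:=\eta(L)-b$ and $h:=\ov d-b$. The harmonic function $\psi-\omega(Y^2-a^2)/2$ is nonnegative on $\Gamma$ and on the bed, and vanishes at the crest. Hence $-\omega a^2/2\le\psi\le m$ and $q(L)\le\omega a$.

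Lemma \ref{nodal}(c) gives $\ov q(0)\le\ov m/h-\ov\omega h/2$. In the strip $a<Y<h$, the function $\ov\psi\ge0$ lies above the laminar solution with boundary values $0$ and $\ov m$. Thus $\ov q(L)\ge Z-\ov\omega h/2$, where $Z:=\ov m/(h-a)$. It follows that $\ov q(L)-\ov q(0)\ge Za/h$ and
\[
(Z-\ov\omega h/2)\,Za/h\le\ov q(L)^2-\ov q(0)^2=Ga+q(L)^2\le Ga+\omega^2a^2 .
\]
So $Z$ is bounded, and with it $\ov m$, $\ov\psi$, $\ov q(0)$ and $Q$.

Green's formula in $D^t$, with the function $h-Y$, and \eqref{R} give
\[
L\ov m\ge\int(h-Y)\,\ov q\,dS\ge\int_0^a(a-Y)\sqrt{GY}\,dY=\tfrac4{15}\sqrt G\,a^{5/2}.
\]
If $a\ge\ov d/2$, this bounds $h-a=\ov m/Z$ from below. Otherwise $h-a\ge\ov d/2$.
\end{proof}

\begin{lemma}\label{grad}
There is an absolute constant $C$ such that, for a wave in $\K$ and concentric discs $B_r\subset B_{2r}$ in the channel,
\[
\sup_{B_r}|\nabla\Psi|\le C\Big(r^{-1}\sup_{B_{2r}}|\Psi|+\sup_{B_{2r}}|R|^{1/2}+(\omega+\ov\omega)r\Big).
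\]
\end{lemma}
\begin{proof}
We use Bernstein's method. By scaling we may assume that $r=1$ and $|\Psi|,|R|,G,\omega,\ov\omega\le1$ in $B_2$. Let $0\le\zeta\le1$ be a cut-off function in $B_2$ which equals $1$ on $B_1$. The function
\[
\Phi:=\zeta^2(|\nabla\Psi|^2-R\chi)+A\Psi^2+3\Psi\chi
\]
is continuous across $\Gamma$, and it suffices to bound its maximum. Off $\Gamma$ we have $\Delta(\zeta^2|\nabla\Psi|^2)\ge-C|\nabla\Psi|^2$. So $\Delta\Phi\ge|\nabla\Psi|^2-C$ for a large absolute constant $A$, which bounds a maximum attained off $\Gamma$.

At a maximum on $\Gamma$ we may assume $q\ge1$. By \eqref{hess}, the signs of the two one-sided normal derivatives give
\begin{align*}
q^2\p_\nu\zeta^2+2\zeta^2q(\omega+\kappa q)&\ge0,\\
q^2\p_\nu\zeta^2+2\zeta^2\ov q(\ov\omega+\kappa\ov q)-\zeta^2G\cos\theta+3\ov q&\le0 .
\end{align*}
The first inequality yields $\zeta^2\kappa\ge-C$. Subtracting it from the second, we get $3\ov q\le-2\zeta^2\kappa R+2q+1\le C+2\ov q$. Hence $q\le\ov q\le C$.
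\end{proof}

Lemmas \ref{bounds} and \ref{grad}, with boundary estimates at the lid, bound $\nabla\Psi$ on $\{y\ge y_0\}$ uniformly on $\K$, for each $y_0>-d$. The next result shows that the interface can degenerate only at the level of the troughs.

\begin{thm}\label{reg}
Consider a sequence in $\K$, and let $y_0>-d$ and $\delta>0$ be such that $R_n\ge\delta$ on $\Gamma_n\cap\{y\ge y_0\}$. Along a subsequence, the interfaces converge locally smoothly in $\{y>y_0\}$ to an embedded curve, possibly empty, and the stream functions converge smoothly up to it from each side. The limiting curve has no vertical tangent.
\end{thm}
\begin{proof}
Let $N:=|D^2\Psi|+|D^3\Psi|^{1/2}$. On $\Gamma$ we take the larger one-sided value and add $|\kappa|+|\p_\tau\kappa|^{1/2}$. We claim that $(y-y_0)N_n$ is bounded above. If not, pass to a subsequence on which its maximum tends to infinity. Let $z_n$ be a maximum point, put $r_n:=1/N_n(z_n)\to0$, and consider $\Psi_n(z_n+r_nz)/r_n$. After this rescaling $N(0)=1$, and $N\le2$ above a horizontal line which recedes to $-\infty$. The gradients stay bounded, while $G,\omega,\ov\omega\to0$ and the period tends to infinity. Estimates for harmonic functions show that the interfaces stay within a bounded distance of the origin.

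\emph{The rescaled interfaces do not collapse on bounded sets.} Each half period is a monotone arc, so its chords are at least $2^{-1/2}$ times the corresponding arclengths. It therefore suffices to show that a point at arclength $l$ from a crest or trough has distance at least $c\min\{l,1\}$ from the vertical axis through that crest or trough. For a crest this holds because $\theta=0$ there and $|\kappa|\le2$. For a trough, let $x$ be the distance to the axis. Since $\ov v=0$ on the axis and $|\nabla\ov v|\le2$, we have $\sqrt\delta\,|\sin\theta|\le|\ov v|\le2x$ on the arc of length $\min\{l,1\}$ below the point. So either $x\ge\sqrt\delta/4$ or $x\ge\min\{l,1\}/2$.

\emph{The limit is trivial.} By Lemma \ref{schauder}, a subsequence converges smoothly to a solution in the plane with bounded gradient, no vorticity, constant $R\ge\delta$, and $\ov u\ge0$. Let $\Theta$ be a smooth function on the half-plane $\{\ov u\ge0\}$ which equals the polar angle where $\ov u^2+\ov v^2\ge\delta$. Define the one-form
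\[
\beta:=u\,dv-v\,du\ \text{ in the lower fluid},\qquad
\beta:=\ov u\,d\ov v-\ov v\,d\ov u-R\,d\big(\Theta(\ov u,\ov v)\big)\ \text{ in the upper fluid}.
\]
From both sides, $\beta$ restricts to $q^2d\theta$ on the interface. Moreover $|\beta|\le C|D^2\Psi|$ and $d\beta=-|D^2\Psi|^2dx\wedge dy$. Stokes' theorem for $\zeta^2\beta$ and the Cauchy--Schwarz inequality give
\[
\int\zeta^2|D^2\Psi|^2\le C\int|\nabla\zeta|^2\qquad\text{for all }\zeta\in C_c^\infty(\R^2).
\]
Logarithmic cut-off functions show that $D^2\Psi=0$ in both fluids, and then $\kappa=0$ by \eqref{hess}. This contradicts $N(0)=1$ and proves the claim.

The argument against collapse now applies at a fixed scale, and Lemma \ref{schauder} gives the asserted convergence.

Suppose that $\theta=\pi/2$ at a point of the limiting curve. The curve lies in $Y\ge0$, so $Y>0$ at that point. The function $w$ of Lemma \ref{nodal}(d) is still nonnegative, and it vanishes at the point from both sides. The signs of its normal derivatives give $Y\p_\tau q\le q$ and $Y\p_\tau\ov q\ge\ov q$. By \eqref{bc} and \eqref{R},
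\[
GY/2=Y(\ov q\,\p_\tau\ov q-q\,\p_\tau q)\ge\ov q^2-q^2\ge GY,
\]
which is impossible.
\end{proof}

\begin{remark}\label{local}
Let $B$ be a disc in the channel with $B\subset\{0<x<L\}$, so that $B$ meets only one monotone arc of $\Gamma$. Replace the weight $y-y_0$ by the distance to $\p B$. The same proof bounds $\kappa$ in the concentric disc of half the radius. The bound depends only on the radius, on upper bounds for $|\nabla\Psi|,\gamma,G$ in $B$, and on a positive lower bound for $R$ in $B$.
\end{remark}

\section{Bifurcation analysis and the main result}\label{S3}

For a given profile, write $\psi=mH-\omega T$. Here $H$ is harmonic with $H=0$ on $\Gamma$ and $H=1$ on the bed, and $-\Delta T=1$ with zero boundary values. Since $H_\nu<0$ on $\Gamma$, we can define $M(\eta):=\omega T_\nu/H_\nu$, evaluated at $x=0$. Then $M(0)=\omega d^2/2$, and
\begin{equation}\label{M}
q(0)\text{ has the same sign as }M(\eta)-m .
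\end{equation}
We introduce parameters $t,\lambda$ by
\begin{equation}\label{flux}
m=(1-t)M(\eta)+t\,\omega d^2/2,\qquad\ov m=\lambda\ov d+\ov\omega\,\ov d^{\,2}/2 .
\end{equation}
Let $F(t,\lambda,\eta)\in X^2$ be the function $\ov q^2-q^2-G\eta$ minus its mean. Flattening the layers as in \cite[Section 3]{M} shows that $M$ and $F$ are real-analytic. For $t=1$, the equation $F=0$ is the one studied in \cite{M}, without surface tension. The waves in $\K$ solve it with $t=0$.

We have $F(t,\lambda,0)=0$. The lower fluid does not contribute to the linearisation at $\eta=0$, because $q=0$ there. As in \cite{M},
\[
\p_\eta F(t,\lambda,0)\cos(nkx)=\mu_n(\lambda)\cos(nkx),\qquad
\mu_n(\lambda):=2\lambda^2nk\coth(nk\ov d)+2\ov\omega\lambda-G .
\]
For $\lambda>0$, $\mu_n(\lambda)$ is strictly increasing in $n$ and $\mu_n'(\lambda)>0$. Let $\Lambda$ be the positive zero of $\mu_1$.

\begin{lemma}\label{fred}
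At every zero of $F$ with $\ov q>0$, the operator $\p_\eta F:X^3\to X^2$ is Fredholm of index zero.
\end{lemma}
\begin{proof}
The wave is smooth by Lemma \ref{schauder}. If $\eta$ is varied in the direction $f$, the variations of $\psi,\ov\psi$ are harmonic, constant on the walls, and equal to $-uf,-\ov uf$ on $\Gamma$. Up to compact terms, $\p_\eta F\,f=2\ov q\,\ov{\mathcal N}(\ov uf)+2q\,\mathcal N(uf)$, where $\mathcal N,\ov{\mathcal N}$ are the Dirichlet--Neumann operators of the layers. Both have principal part $\cos\theta\,|D_x|$. So $\p_\eta F$ is a compact perturbation of $2(u^2+\ov u^2)|D_x|$ followed by subtraction of the mean. The coefficient is even and positive, which gives the claim.
\end{proof}

To remove the laminar flows, write $\eta=s(-\cos(kx)+\xi)$, where $\xi\in X^3$ has no $\cos(kx)$ component, and set
\[
\F(t,p):=s^{-1}F(t,\lambda,\eta),\qquad p=(s,\lambda,\xi).
\]
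We consider this map on the open set where $-d<\eta<\ov d$ and $\ov q>0$. It extends analytically across $s=0$. On $s=0$ the only zero of $\F(t,\cdot)$ is $p_0:=(0,\Lambda,0)$, and $\p_{(\lambda,\xi)}\F(t,p_0)$ is invertible. Thus, uniformly for $t\in[0,1]$, the zeros near $p_0$ form a curve $p(t,s)$, $|s|\le s_0$, which is analytic in $(t,s)$. The curve $p(1,\cdot)$ is that of \cite{M}. By Lemma \ref{fred}, $\p_p\F$ is Fredholm of index one at all zeros. Profiles in $\K$ are monotone on $[0,L]$, so they have $s>0$, and we identify $\K$ with a set of zeros of $\F(0,\cdot)$.

\begin{lemma}\label{open}
Let $(t,p)$ be a zero of $\F$ with $0\le t\le1$. Suppose that either $p=p(t,s)$ with $0<s\le s_0$, where $s_0$ is small, or $(t,p)$ is sufficiently close to a given point of $\{0\}\times\K$. Then the wave belongs to $\K$ if $t=0$ and to $\W$ if $t>0$.
\end{lemma}
\begin{proof}
Put $E:=\psi_{xy}+\eta'\psi_{yy}$. Since $\psi_x+\eta'\psi_y=0$ on $\Gamma$,
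\begin{equation}\label{E}
\frac d{dx}\psi_y(x,\eta(x))=E(x,\eta(x)),\qquad(\psi_x+\eta'\psi_y)(x,y)=-\int_y^{\eta(x)}E(x,y')\,dy' .
\end{equation}

In the first case, $\eta=-s\cos(kx)+O(s^2)$ and $m-\omega d^2/2=O(s)$, uniformly in $t$. So (W1) holds, and Schauder estimates give
\[
\psi=\omega y^2/2-(m-\omega d^2/2)\,y/d+O(s^2)\quad\text{in }C^{3+\alpha}.
\]
Applying this with $m=M(\eta)$, we find $M(\eta)=\omega d^2/2-\omega ds+O(s^2)<\omega d^2/2$. By \eqref{M} and \eqref{flux}, $q(0)=0$ if $t=0$ and $q(0)<0$ if $t>0$. Also $q(L)=\omega(2-t)s+O(s^2)>0$. The function $\psi_{xy}$ is $O(s^2)$ in $C^1$ and vanishes for $x=0,L$. Hence $E\ge cs\sin(kx)$ in $D^b$ for some $c>0$. The first identity in \eqref{E} now gives $q\ge0$ for $t=0$, and (W2) for $t>0$. The second excludes stagnation points below $\Gamma$ with $0<x<L$. As $\psi_{yy}>0$, there is none below the trough and exactly one below the crest. Differentiating the second identity at $x=L$ shows that $\psi_{xx}>0$ at that point. This is (W3).

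In the second case, (W1) persists by Lemma \ref{nodal}(b), and $M(\eta)<\omega d^2/2$ persists by Lemma \ref{bounds}. So $q(0)$ has the same sign as before. At the trough of the given wave we have $\psi_{yy}=\omega$ and $E_x=\psi_{xxy}+\omega\eta''>0$. Moreover, $E=0$ on $x=0$ for all waves. Hence there is $\varepsilon>0$ such that all nearby waves satisfy $\psi_{yy}>0$ and $E\ge cx$ in
\[
\{0\le x\le\varepsilon,\ \eta(x)-\varepsilon\le y\le\eta(x)\}.
\]
In this set we argue with \eqref{E} as above. In the rest of the half period, the given wave has $q>0$ and a single, nondegenerate, stagnation point. Both properties persist, and the stagnation point stays on $x=L$ by symmetry.
\end{proof}

Let $\C$ be the connected component of $\W\subset\R^2\times X^3$ which contains Matioc's waves $p(1,s)$, $0<s\le s_0$. By Lemma \ref{open}, it contains $p(t,s)$ for all $0<t\le1$ and $0<s\le s_0$. We can now state the main result.

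\begin{thm}\label{main}
Let $G,d,\ov d,k,\omega>0$ and $\ov\omega\ge0$. There is a sequence in $\C$ whose profiles converge uniformly to a continuous function $\eta<\ov d$, and whose stream functions converge locally uniformly in $-d<y\le\ov d$. Away from the troughs, the limit is a smooth solution of \eqref{P} with $\ov q>q>0$. It satisfies $\eta'>0$ on $(0,L)$, and $\psi<0$ in the whole region $\eta(0)<y<\eta(x)$. Exactly one of the following holds.
\begin{itemize}
\item[(A)] \emph{Stokes corner.} We have $\eta(0)>-d$ and
\[
\lim_{x\to0\pm}\eta'(x)=\pm\frac1{\sqrt3}.
\]
In both fluids $|\nabla\Psi|=O(r^{1/2})$, where $r$ is the distance to the trough.
\item[(B)] \emph{Contact with the bed.} We have $\eta(0)=-d$. The lower layer is a chain of eddies which meet only at the troughs.
\end{itemize}
Case {\rm(A)} holds if $kd\ge6$. Case {\rm(B)} holds if $d\le d_0$, where $d_0>0$ depends on $G,\ov d,k,\omega,\ov\omega$.
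\end{thm}

\begin{remark}
In \cite{M} one has $d=\ov d=1$, so the corner is reached for every $k\ge6$. In case (A), the connected set $\C$ contains a wave of each maximal inclination strictly between $0^\circ$ and $30^\circ$. We do not decide between (A) and (B) for $d_0<d<6/k$. The flux $m$ varies along $\C$, and we make no global claim about the branch on which $m=\omega d^2/2$.
\end{remark}

The proof is completed in Section \ref{S4}. Its topological part is the following.

\begin{prop}\label{cont}
For every $\delta>0$, the closure of $\C$ contains a wave in $\K$ with $\min\{\ov q(0),d+b\}<\delta$.
\end{prop}
\begin{proof}
Let $K$ consist of $p_0$ and the waves in $\K$ with $\min\{\ov q(0),d+b\}\ge\delta$. We first show that $K$ is compact. For a sequence of such waves, Theorem \ref{reg} applies with $y_0=-d+\delta/2$. The limiting curve has no vertical tangent. So, by Lemma \ref{bounds}, a subsequence of $(\lambda_n,\eta_n)$ converges in $\R\times X^3$ to a wave with $\ov q\ge\delta$. If $\eta\not\equiv0$, this wave is in $\K$. If $\eta\equiv0$, then $\lambda\ge\delta$. By the Fredholm property, a subsequence of $\eta_n/\|\eta_n\|$ then converges to a nonzero element of the kernel of $\p_\eta F(0,\lambda,0)$. This element is a multiple of a single $\cos(jkx)$ and is monotone on $[0,L]$. So $j=1$, $\lambda=\Lambda$, and $p_n\to p_0$.

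Fredholm maps are locally proper \cite{Sm}. Covering $K$ by finitely many small balls, we obtain an open set $U\supset K$ and $t_0>0$ with two properties. First, $\F$ is proper and Fredholm on $[0,t_0]\times\ov U$. Second, the conclusion of Lemma \ref{open} holds for all its zeros in this set with $s>0$.

Fix $0<t\le t_0$. Let $\Sigma$ be the compact set of zeros of $\F(t,\cdot)$ in $\ov U\cap\{s\ge0\}$, and let $\Sigma_t$ be the component of $p_0$ in $\Sigma$. We claim that $\Sigma_t$ meets $\p U$. Otherwise $\Sigma_t$ lies in an open and closed subset of $\Sigma$ which misses $\p U$. Then there is an open set $O\ni p_0$ with $\ov O\subset U$ and $\p O\cap\Sigma=\emptyset$. By the Sard--Smale theorem \cite{Sm}, the proper smooth Fredholm map $\F(t,\cdot)$ has regular values $f$ arbitrarily close to $0$. For small $f$, the set
\[
\{p\in\ov O:\ s\ge0,\ \F(t,p)=f\}
\]
misses $\p O$, and it meets $s=0$ transversally in exactly one point. It is thus a compact one-dimensional manifold with a single boundary point, which is impossible.

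Near $p_0$, the set $\Sigma_t$ is the arc $p(t,s)$, $s\ge0$. So $\Sigma_t\setminus\{p_0\}$ is connected. It lies in $\W$ and meets $\C$, hence it lies in $\C$. Choose a point of $\Sigma_t\cap\p U$ for each $t$, and let $t\to0$. By properness, a subsequence converges to a zero of $\F(0,\cdot)$ on $\p U$ with $s\ge0$. This zero is not in $K$. It therefore has $s>0$ and belongs to $\K\setminus K$.
\end{proof}

\section{The limiting wave}\label{S4}

We need three more estimates on $\K$. The first prevents the limiting wave from being flat at the trough.

\begin{lemma}\label{stab}
For a wave in $\K$ and $\zeta\in C_c^\infty((0,L)\times(-\infty,\ov d))$,
\begin{equation}\label{SZ}
\frac G2\int_0^L\zeta(x,\eta(x))^2\,dx\le\int_{D^b\cup D^t}|\nabla\Psi|^2|\nabla\zeta|^2 .
\end{equation}
\end{lemma}
\begin{proof}
In this proof $(u,v)$ denotes the velocity in either fluid. The field $V:=v\nabla u-u\nabla v=v^2\nabla(u/v)$ is divergence free off $\Gamma$. Its normal components on $\Gamma$ are $q\,\p_\tau q$ from below and $\ov q\,\p_\tau\ov q$ from above. So $\operatorname{div}V=\frac G2\sin\theta\,dS$ by \eqref{bc}. By Lemma \ref{nodal}, the function $f:=\max\{u,0\}/v$ equals $\cot\theta$ on both sides of $\Gamma$, vanishes near the bed, and is Lipschitz on the support of $\zeta$. Testing with $\zeta^2f$ gives
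\[
\frac G2\int_\Gamma\zeta^2\cos\theta\,dS=-\int v^2\big(\zeta^2|\nabla f|^2+2f\zeta\,\nabla f\cdot\nabla\zeta\big)\le\int v^2f^2|\nabla\zeta|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{depth}
Every wave in $\K$ satisfies $|b|<(1+\sqrt{2/3})L$. In particular $k|b|<5.71$.
\end{lemma}
\begin{proof}
All integrals are taken over $0<x<L$. The field $(|\nabla\Psi|^2+2\gamma\Psi)(0,1)-2\Psi_y\nabla\Psi$ is divergence free in each fluid, so
\begin{equation}\label{mom}
\int q^2dx=\int\big(\psi_y(x,-d)^2-2\omega m\big)dx,\qquad
\int\ov q^2dx=\int\big(\ov\psi_y(x,\ov d)^2-2\ov\omega\,\ov m\big)dx .
\end{equation}

\emph{The lower fluid.} By Lemma \ref{nodal}(c) and the maximum principle, $\psi\ge-\omega x(2L-x)/2$ for $0\le x\le2L$. Hence $\psi\ge-\omega L^2/2$ and $\varphi\ge-\omega L^2/3$. Since $q\ge0$, we have $\varphi''\le\omega$ on $(-d,\infty)$ in the sense of distributions. Thus $-\omega L^2/3\le r\varphi'(b)+\omega r^2/2$ for all $r>0$, which gives $\varphi'(b)\ge-\sqrt{2/3}\,\omega L$. By \eqref{Jm},
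\begin{equation}\label{Jlow}
J\ge\omega L\big(|b|-\sqrt{2/3}\,L\big),\qquad m\le\tfrac\omega2\big((d+b+L)^2-L^2\big).
\end{equation}
Choose $y_1>-d$ so that $P(y):=\frac\omega2((y_1-y)^2-L^2)$ equals $m$ at $y=-d$. Then $y_1\le b+L$, so $P\le0$ on $\Gamma\cap\{y\le y_1\}$. The maximum principle gives $\psi\ge P$ in $\Omega^b\cap\{y<y_1\}$. Hence $P'\le\psi_y<0$ on the bed, and
\begin{equation}\label{bed}
\psi_y(x,-d)^2\le2\omega m+\omega^2L^2,\qquad\int q^2dx\le\omega^2L^3 .
\end{equation}

\emph{The upper fluid.} Put $\ell:=L^{-1}\int\ov q\,dS$. The mean of $\ov\psi_y$ on the lid is $\ell+\ov\omega\ov d$. We claim that
\begin{equation}\label{ell}
\ov m\le\ell\,\ov d+\ov\omega\,\ov d^{\,2}/2,\qquad L\ell^2\le\int\ov q^2dx=\int q^2dx+LQ .
\end{equation}
Let $\ov H$ be harmonic in $\Omega^t$ with values $0$ on $\Gamma$ and $1$ on the lid, and let $e:=\int_{D^t}|\nabla\ov H|^2$. From $\int_{D^t}\ov H_y=L$ and $|D^t|=L\ov d$ we get $e\ge L/\ov d$. The harmonic function $f:=\ov\psi-\ov\omega y^2/2-\ell y$ has a constant value $f_0$ and zero total flux on the lid, and $f\le-\ell y$ on $\Gamma$. Green's formula gives
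\[
f_0e=\int_\Gamma f\,\ov H_\nu\,dS\le-\ell\int_\Gamma y\,\ov H_\nu\,dS=-\ell(e\ov d-L)\le0 .
\]
This is the first inequality in \eqref{ell}. The second follows from it by \eqref{mom} and the Cauchy--Schwarz inequality.

\emph{Conclusion.} The function $R$ is affine, with $R(b)>0$ and $R(0)=Q>0$. So $\int\sqrt R\,dS\ge\int_b^0\sqrt R\,dy\ge\frac23|b|\sqrt Q$. We apply Minkowski's inequality to $\ov q=(q^2+R)^{1/2}$, and then use \eqref{ell} and \eqref{bed}:
\[
J^2+\tfrac49b^2Q\le(L\ell)^2\le\omega^2L^4+L^2Q .
\]
If $|b|\ge(1+\sqrt{2/3})L$, then $J\ge\omega L^2$ by \eqref{Jlow}, and $\frac49b^2>L^2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{thin}
There are $d_0,c_0>0$, depending only on $G,\ov d,k,\omega,\ov\omega$, such that $\ov q(0)\ge c_0$ on $\K$ whenever $d\le d_0$.
\end{lemma}
\begin{proof}
The constants below do not depend on $d\le1$. The divergence theorem gives $\int_0^L|\psi_y(x,-d)|\,dx=\omega Ld-J\le\omega Ld$. With \eqref{mom}, \eqref{bed} and \eqref{ell}, this yields
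\[
\ell^2\le\ov q(0)^2+Cd,\qquad\int_{D^b}|\nabla\psi|^2=m\int_0^L|\psi_y(x,-d)|\,dx-\omega\int_{D^b}\psi\le Cd .
\]
Suppose that $\max\{d,\ell\}\le\delta<\min\{1,\ov d/3\}$. By \eqref{ell} and the maximum principle, $\ov\psi\le\ov\omega Y^2/2+\ell Y$. So $\ov\psi\le C\delta^2$ for $y\le3\delta$, and Caccioppoli's inequality gives $\int_{D^t\cap\{y<2\delta\}}|\nabla\ov\psi|^2\le C\delta^3$.

The function $\eta+d$ is positive and increasing on $[0,L]$ with mean $d$, so $\eta\le d$ on $[0,L/2]$. In \eqref{SZ} take $\zeta=\zeta_1(x)\zeta_2(y)$. Here $\zeta_1\not\equiv0$ is fixed with support in $(0,L/2)$, and $\zeta_2$ equals $1$ on $[-d,\delta]$ and $0$ for $y\ge2\delta$. We obtain $1\le C(\delta+d/\delta^2)$. This is false if we first fix $\delta$ small and then take $d$ small. For such $d$ we must have $\ell>\delta$, and hence $\ov q(0)^2\ge\delta^2-Cd\ge\delta^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
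By Proposition \ref{cont}, there are waves in $\K\cap\ov\C$ with $\min\{\ov q_n(0),d+b_n\}\to0$. Each is a limit of waves in $\C$, so it suffices to study this sequence.

Along a subsequence, $b_n,m_n,\ov m_n,Q_n$ converge. The monotone arcs $\Gamma_n\cap\{0\le x\le L\}$ converge to a monotone arc starting at $(0,b)$, and we call its even periodic extension $\Gamma$. The functions $\Psi_n$ converge locally uniformly in $y>-d$, with locally bounded gradients, and smoothly off the null set $\Gamma$. By \eqref{R}, Theorem \ref{reg} applies for every $y_0>b$. So $\Gamma\cap\{y>b\}$ is smooth and has no vertical tangent. It follows that $\Gamma$ is the graph of a continuous function $\eta$ with mean zero, and $\eta_n\to\eta$ uniformly. Lemma \ref{bounds} gives $\eta<\ov d$.

We show below that $\eta>b$ on $(0,L]$. The first two paragraphs of the proof of Lemma \ref{nodal} then apply away from the troughs and give the strict inequalities in the theorem. If $b>-d$, then $\ov q_n(0)\to0$. The two criteria at the end of the theorem therefore follow from Lemmas \ref{depth} and \ref{thin}.

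We shall use that every wave satisfies, in the sense of distributions,
\begin{equation}\label{meas}
\Delta\Psi=\gamma+(\ov q-q)\,dS,\qquad\Delta(\Psi\chi)=\ov\omega\chi+\ov q\,dS .
\end{equation}

\medskip\noindent\emph{The case $b=-d$.} Suppose that $\eta=-d$ on $[-x_1,x_1]$ with $x_1>0$. For $0\le\zeta\in C_c^\infty(-x_1,x_1)$, Green's formula and Lemma \ref{nodal}(c) give
\[
\int_{\Gamma_n}q_n\zeta\,dS\le\int_{\Omega^b_n}(\omega\zeta-\psi_n\zeta'')\longrightarrow0 .
\]
By monotonicity, the total variation of $\eta_n$ on $[-x_1,x_1]$ tends to zero, so $dS\to dx$ there. By \eqref{R}, $\ov q_n\,dS\to\sqrt{R(-d)}\,dx$ on $|x|<x_1$. Put
\[
P(y):=\sqrt{R(-d)}\,(y+d)+\ov\omega(y+d)^2/2,
\]
and extend both $P$ and $\Psi\chi$ by zero below the bed. By \eqref{meas}, $\Psi\chi-P$ is harmonic in $\{|x|<x_1,\ y<\ov d\}$. It vanishes for $y<-d$, and hence everywhere in this set. By analyticity, $\ov\psi=P$ in $\Omega^t$. Since $\ov\psi=0$ at the crest, which lies above the bed, we get $P\equiv0$. This contradicts $\ov q>0$ at the crest. So $\eta>-d$ on $(0,L]$, and (B) holds.

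\medskip\noindent\emph{The case $b>-d$.} Move the origin to the trough, so that $R=Gy$ in the limit, and write $z=x+iy$.

\emph{Step 1: growth at the trough.} A monotone arc has length at most $4r$ in a disc of radius $r$. By \eqref{R} and \eqref{meas}, $\mu:=\Delta\Psi$ is a nonnegative measure near the origin, with
\[
\mu(B_r(z))\le Cr(|z|+r)^{1/2}.
\]
In a small disc $B$ about the origin, $\Psi$ differs by a harmonic function from
\[
\frac1{2\pi}\int_B\Big(\log\Big|1-\frac z{z'}\Big|+\operatorname{Re}\frac z{z'}\Big)\,d\mu(z').
\]
The modulus of the integrand is at most $C|z|^2/|z'|^2$ for $|z'|\ge2|z|$, and at most $C|z|/|z'|+\big|\log(|z-z'|/|z|)\big|$ otherwise. Summation over dyadic annuli shows that the integral is $O(|z|^{3/2})$. Since $\Psi$ is even in $x$ and vanishes at the origin, $\Psi=cy+O(|z|^{3/2})$ for some $c$. By Lemma \ref{nodal}(c), $\Psi\ge0$ on the vertical axis on both sides of the origin, so $c=0$. Applying Lemma \ref{grad} to $\Psi_n$ and letting $n\to\infty$, we obtain
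\begin{equation}\label{growth}
|\Psi|\le C|z|^{3/2},\qquad|\nabla\Psi|\le C|z|^{1/2}.
\end{equation}

\emph{Step 2: homogeneity.} We follow \cite{VW,VW2}. For each wave, the field
\[
V:=(|\nabla\Psi|^2+2\gamma\Psi+R\chi)\,z-2(z\cdot\nabla\Psi)\nabla\Psi
\]
has normal component $-q^2\,z\cdot\nu$ on both sides of the interface. Its divergence can therefore be computed in each fluid separately. By bounded convergence, the limit satisfies
\[
\operatorname{div}V=4\gamma\Psi+3Gy\chi,\qquad\operatorname{div}(\Psi\nabla\Psi)=|\nabla\Psi|^2+\gamma\Psi .
\]
Define
\[
W(r):=r^{-3}\int_{B_r}(|\nabla\Psi|^2+Gy\chi)-\tfrac32r^{-4}\int_{\p B_r}\Psi^2 .
\]
Integrating the two identities over $B_r$ and using \eqref{growth}, we find for almost every small $r$
\[
W'(r)=2r^{-5}\int_{\p B_r}\big(z\cdot\nabla\Psi-\tfrac32\Psi\big)^2+O(r^{-1/2}).
\]
The function $W$ is bounded by \eqref{growth}. So $|z|^{-5}(z\cdot\nabla\Psi-\frac32\Psi)^2$ is integrable near the origin.

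Let $r_j\to0$. Along a subsequence, $r_j^{-3/2}\Psi(r_jz)$ converges locally uniformly to a function $\Psi_0$, and $r_j^{-1}\Gamma$ converges to a curve $\Gamma_0$. This curve consists of an unbounded monotone arc from the origin in the closed first quadrant, together with its mirror image. Off $\Gamma_0$ the convergence is smooth and $\Psi_0$ is harmonic. Also $\Psi_0=0$ on $\Gamma_0$. The integrability just proved shows that $\Psi_0$ is homogeneous of degree $3/2$.

\emph{Step 3: the angle.} Let $\Omega_0$ be the open region above $\Gamma_0$, which is connected or empty. We have $\Psi_0\ge0$ in $\Omega_0$, and $\Psi_0\le0$ in the rest of $\{y>0\}$ by Lemma \ref{nodal}(a). The inequality $\Delta(\Psi\chi)\ge\sqrt{Gy}\,dS$, which comes from \eqref{R} and \eqref{meas}, and the inequality \eqref{SZ} are invariant under the rescaling. Both pass to the limits $n\to\infty$ and $j\to\infty$, by lower semicontinuity of length and by bounded convergence of the gradients.

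Suppose that $\Psi_0$ is nowhere positive in $\Omega_0$. The first inequality forces $\Gamma_0$ to be the $x$-axis. In the lower half-plane, $\Psi_0$ is then harmonic, vanishes on the boundary, and is homogeneous of non-integer degree. By reflection it is zero. So $\Psi_0\equiv0$, which contradicts \eqref{SZ} for any test function not vanishing on the positive $x$-axis.

Thus $\Psi_0>0$ in $\Omega_0$, and $\Omega_0=\{\Psi_0>0,\ y>0\}$ is a symmetric sector. It carries a positive harmonic function of degree $3/2$ with zero boundary values, so its opening is $2\pi/3$. Hence $\Gamma_0=\{y=|x|/\sqrt3\}$ for every sequence $r_j$. In particular, $\eta>b$ on $(0,L]$.

Finally, apply Remark \ref{local} to $r^{-3/2}\Psi_n(rz)$ in the disc of radius $1/2$ about $(\sqrt3,1)$. By Lemma \ref{grad} and \eqref{growth}, its hypotheses hold with constants independent of small $r$, once $n$ is large. So the curvature of $r^{-1}\Gamma$ near $(\sqrt3,1)$ stays bounded as $r\to0$. The convergence to $\Gamma_0$ is therefore in $C^1$ there, which means that $\eta'(x)\to1/\sqrt3$ as $x\to0+$. Together with \eqref{growth}, this is (A).
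\end{proof}

\end{document}
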